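\documentclass{amsart}

\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{conj}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Newt}{Newt}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Div}{div}

\begin{document}

\begin{abstract}
We prove a Torelli theorem for Laurent polynomials in two variables: outside the case of genus one, the bulk-deformed periods determine the polynomial up to mutation. As an application, we prove the conjecture of Akhtar, Coates, Corti, Heuberger, Kasprzyk, Oneto, Petracci, Prince and Tveiten that the classical period of a Fano polygon determines its mutation class. The main step is a reconstruction theorem valid in any number of variables.
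\end{abstract}

\title[Bulk-deformed periods and a Torelli theorem]{Bulk-deformed periods of Laurent polynomials, wall-crossing and a Torelli theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section{Introduction}

Mirror symmetry describes a Fano variety by a Laurent polynomial $f$. It predicts that the regularized quantum period of the variety equals the classical period
\[
\pi_f(s)=\sum_{m\geq 0}\tau(f^m)s^m,
\]
where $\tau$ denotes the constant term \cite{CCGGK}. The polynomial $f$ is far from unique. In two variables it can be changed by the wall-crossing transformations
\begin{equation}\label{eqn:wall}
x\mapsto x,\qquad y\mapsto (1+cx)\,y,\qquad c\in\C^*,
\end{equation}
which are called mutations when the result is again a Laurent polynomial. Mutations preserve the period \cite{ACGK}. The program of classifying Fano varieties through their mirrors uses the period to recognize a mutation class, so one wants to know whether any information is lost.

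For del Pezzo surfaces with cyclic quotient singularities, the question was made precise in \cite{ACC}. To a Fano polygon $P$ one attaches an affine space $L^T_P$ of maximally mutable Laurent polynomials, whose parameters are mirror to twisted sectors of the orbifold (see Section \ref{sec:polygons}). The following is the first of the two conjectures stated in \cite{ACC} after Conjectures A and B.

\begin{conj}[\cite{ACC}]\label{conj:ACC}
Let $P_1$ and $P_2$ be Fano polygons with the same singularity content. Suppose that there is an affine-linear isomorphism $\varphi\colon L^T_{P_1}\to L^T_{P_2}$ with $\pi_{\varphi(f)}=\pi_f$ for all $f\in L^T_{P_1}$. Then $P_1$ and $P_2$ are mutation equivalent.
\end{conj}

The cases known to us rest on classification. Kasprzyk--Nill--Prince \cite{KNP} listed the mutation classes whose basket is empty or consists of $\frac13(1,1)$ points, and the periods can then be compared one by one \cite{ACC,OP}. For general baskets, Tveiten \cite{Tv} described the local monodromy of the period in terms of the polygon.

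In this paper we prove Conjecture \ref{conj:ACC} by reversing an argument of Hong--Lin--Zhao \cite{HLZ}, which builds on work of Gross \cite{Gr}. They deform the potential of a toric Fano surface over the ring
\[
R_k=\C[t_1,\dots,t_k]/(t_1^2,\dots,t_k^2).
\]
The deformed potential depends on a chamber, but its period does not. They compute the coefficients of this period as constant terms of products, one factor for each of several discs glued at a point. We regard the parameters of $L^T_P$ as bulk parameters of this kind. The coefficients of the deformed period then form a trace on an algebra, and we show that this trace recovers the potential up to wall-crossing.

The method is not limited to maximally mutable polynomials. Call $f$ \emph{convenient} if the origin is an interior point of its Newton polytope. Call it \emph{indecomposable} if it is not a polynomial of degree at least two in another Laurent polynomial. In two variables we attach to each convenient $f$ a \emph{bulk space} $\Theta_f$. It consists of the Laurent polynomials without constant term that are supported in the interior of $\Newt(f)$ and admit every mutation that $f$ admits (Definition \ref{def:bulk}). For indecomposable $f$, the general fibre has a natural compactification of arithmetic genus $1+\dim\Theta_f$.

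\begin{theorem}[Theorem \ref{thm:torelli}]\label{thm:intro1}
Let $f_1,f_2$ be convenient indecomposable Laurent polynomials in two variables, with $\Theta_{f_1}\neq0$. Then $f_1$ and $f_2$ are mutation equivalent if and only if there is a linear isomorphism $\varphi\colon\Theta_{f_1}\to\Theta_{f_2}$ such that
\[
\pi_{f_1+\theta}=\pi_{f_2+\varphi(\theta)}\qquad\text{for all }\theta\in\Theta_{f_1}.
\]
\end{theorem}

The statement fails if one allows $\Theta_{f_1}=0$, and it fails if one compares only the undeformed periods. We give examples in Section \ref{sec:examples}. As a consequence of Theorem \ref{thm:intro1} we obtain the following.

\begin{theorem}[Theorem \ref{thm:polygons}]\label{thm:intro2}
Conjecture \ref{conj:ACC} holds for all Fano polygons. The assumption on the singularity content is not needed.
\end{theorem}

The main step works in every dimension. We say that a potential with a space of bulk directions is \emph{separating} if these functions embed the torus birationally, or do so up to a cyclic cover detected by the volume form (Definition \ref{def:sep}).

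\begin{theorem}[Theorem \ref{thm:reconstruction}]\label{thm:intro3}
In any number of variables, the bulk-deformed periods are a complete invariant of separating data up to birational maps that preserve the invariant volume form up to sign.
\end{theorem}

That a trace should determine a mirror algebra is the theme of the Frobenius structure conjecture of Gross--Hacking--Keel \cite{GHK}, studied by Mandel \cite{Ma} and Keel--Yu \cite{KY}. There one knows the trace of every product of theta functions. A period sees only the subalgebra generated by the potential and its bulk directions, and this subalgebra need not have the right function field. We prove that the trace is nondegenerate on it using a theorem of Duistermaat--van der Kallen \cite{DK}, and we recover the missing cover by integration by parts. The passage from a birational map to a chain of mutations uses a theorem of Hacking--Keating \cite{HK}, as in Lutz's classification of polygons with empty basket \cite{Lu}.

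\subsection*{Outline of the paper}
Section \ref{sec:prelim} sets up bulk-deformed periods and recalls the two theorems just mentioned. In Section \ref{sec:surfaces} we attach a log Calabi--Yau surface to a potential and identify the bulk space with the canonical system of a fibre. Section \ref{sec:examples} contains examples. In Section \ref{sec:torelli} we prove the reconstruction theorem and the Torelli theorem. Finally, Section \ref{sec:polygons} treats Fano polygons.

\subsection*{Notations}
\begin{enumerate}
\item[$\bullet$] $N$ is a lattice of rank $n$, $M$ is its dual, and $T=\Spec\C[N]$. We write $\C(T)$ for the function field and $\Omega=\frac{dz_1}{z_1}\wedge\dots\wedge\frac{dz_n}{z_n}$. When there are two tori, these symbols carry an index.
\item[$\bullet$] $\tau(F)=(2\pi i)^{-n}\int_\gamma F\Omega$ is the constant term of $F\in\C[N]$. Here $\gamma$ is any compact torus $\{|z_j|=\rho_j\}$.
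\item[$\bullet$] For primitive $w\in M$, $\nu_w$ is the toric valuation $\nu_w(F)=\min\langle w,\Newt(F)\rangle$.
\item[$\bullet$] A birational map $\Phi\colon T_1\dashrightarrow T_2$ is \emph{volume preserving} if $\Phi^*\Omega_2=\pm\Omega_1$.
\end{enumerate}

\section{Preliminaries}\label{sec:prelim}

\subsection{Bulk-deformed periods}
For $W\in\C[N]\otimes R_k$ put
\[
\Pi(W)=\frac1{(2\pi i)^n}\int_\gamma e^{W/\hbar}\,\Omega=\sum_{m\geq0}\frac{\tau(W^m)}{m!}\,\hbar^{-m}.
\]
For $k=0$ this carries the same information as $\pi_W$.

\begin{defn}
A \emph{bulk datum} is a pair $(f,\Theta)$, where $f\in\C[N]$ is convenient and $\Theta\subset\C[N]$ is a finite-dimensional subspace. Its $k$th order \emph{bulk-deformed potentials} are
\[
W_k=f+t_1\theta_1+\dots+t_k\theta_k,\qquad \theta_1,\dots,\theta_k\in\Theta,
\]
and the series $\Pi(W_k)$ are its \emph{bulk-deformed periods}.
\end{defn}

\begin{lemma}\label{lem:moments}
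Let $(f_1,\Theta_1)$ and $(f_2,\Theta_2)$ be bulk data and let $\varphi\colon\Theta_1\to\Theta_2$ be a linear isomorphism. The following are equivalent.
\begin{enumerate}
\item $\pi_{f_1+\theta}=\pi_{f_2+\varphi(\theta)}$ for all $\theta\in\Theta_1$.
\item $\Pi(f_1+\sum t_j\theta_j)=\Pi(f_2+\sum t_j\varphi(\theta_j))$ for all $k$ and all $\theta_1,\dots,\theta_k\in\Theta_1$.
\item $\tau(f_1^m\theta_1\cdots\theta_k)=\tau(f_2^m\varphi(\theta_1)\cdots\varphi(\theta_k))$ for all $m,k\geq 0$ and all $\theta_j\in\Theta_1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Condition (1) is a sequence of identities between polynomial functions on $\Theta_1$. They remain valid at points with values in $R_k$, which gives (2). Since $t_j^2=0$, we have $e^{W_k/\hbar}=e^{f/\hbar}\prod_j(1+t_j\theta_j/\hbar)$. Hence the coefficient of $t_1\cdots t_k\hbar^{-m-k}$ in $\Pi(W_k)$ is $\tau(f^m\theta_1\cdots\theta_k)/m!$, and (2) implies (3). The binomial theorem shows that (3) implies (1).
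\end{proof}

When these conditions hold, we say that $\varphi$ \emph{identifies the periods}. The invariance of periods under wall-crossing has the following standard extension.

\begin{lemma}\label{lem:invariance}
Let $\Phi\colon T_1\dashrightarrow T_2$ be birational with $\Phi^*\Omega_2=c\,\Omega_1$ for a constant $c$. Then $c=\pm1$. If $F$ and $\Phi^*F$ are both Laurent polynomials, then $\tau(\Phi^*F)=\tau(F)$.
\end{lemma}

\begin{proof}
The map $\Phi$ is regular outside a hypersurface of $T_1$. Choose $\gamma$ disjoint from this hypersurface, that is, over a point outside its amoeba. Integrating $\Omega_2$ shows that $\Phi_*[\gamma]$ is $c$ times the standard generator of $H_n(T_2;\Z)$. So $c\in\Z$, and by symmetry $c^{-1}\in\Z$. Integrating $\Phi^*(F\Omega_2)$ over $\gamma$ gives $c\,\tau(\Phi^*F)=c\,\tau(F)$.
\end{proof}

\begin{theorem}[Duistermaat--van der Kallen \cite{DK}]\label{thm:DK}
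If $F\in\C[N]$ and $0\in\Newt(F)$, then $\tau(F^m)\neq0$ for some $m\geq1$.
\end{theorem}

\subsection{Mutations}\label{subsec:mutations}
From here to the end of Section \ref{sec:examples}, $N$ has rank two. For each primitive $w\in M$, fix monomials $x,y$ which correspond to a basis of $N$ and satisfy $\nu_w(x)=0$ and $\nu_w(y)=1$. Write a Laurent polynomial as $F=\sum_jF_j(x)y^j$.

\begin{defn}
Let $c\in\C^*$ and $k\geq0$. We say that $F$ is \emph{$(w,c,k)$-mutable} if $(1+cx)^{kj}$ divides $F_{-j}$ for every $j\geq1$.
\end{defn}

Equivalently, $F$ remains a Laurent polynomial when \eqref{eqn:wall} is applied $k$ times. Two Laurent polynomials are \emph{mutation equivalent} if they are joined by a chain of Laurent polynomials in which each step is a transformation \eqref{eqn:wall} or an isomorphism of tori. By the latter we mean a monomial change of variables composed with a rescaling of the variables. All these maps are volume preserving.

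Let $P$ be a lattice polygon with the origin in its interior. Put $h_w=-\min\langle w,P\rangle\geq1$, and let $\ell_w$ be the lattice length of the face on which this minimum is attained. Thus $\ell_w=0$ unless $w$ is the inner normal of an edge. In the coordinates dual to $x,y$, write $P=\{\alpha(j)\leq i\leq\beta(j)\}$, where $j$ ranges over an interval. If $\ell_w\geq h_w$, the \emph{mutation} of $P$ in direction $w$ is the polygon
\[
\{\alpha(j)\leq i\leq\beta(j)+j\}.
\]
Polygons are considered up to $GL_2(\Z)$. Multiplying $F_j$ by $(1+cx)^j$ fixes its lowest exponent and adds $j$ to its highest one. So mutation equivalent convenient Laurent polynomials have mutation equivalent Newton polygons \cite{ACGK}.

\subsection{Toric models}
A \emph{Looijenga pair} $(Y,D)$ is a smooth projective rational surface with an anticanonical cycle of rational curves. A \emph{corner blow-up} is the blow-up of a node of $D$, and its boundary is the reduced total transform. An \emph{interior blow-up} is the blow-up of a smooth point of $D$, and its boundary is the strict transform. A \emph{toric model} is a diagram
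\[
(Y,D)\longleftarrow(\widetilde Y,\widetilde D)\longrightarrow(\overline Y,\overline D),
\]
in which $(\overline Y,\overline D)$ is a smooth toric pair, the left map is a sequence of corner blow-ups, and the right map is a sequence of interior blow-ups. It embeds the open torus of $\overline Y$ in $Y\setminus D$.

Suppose that the fan of $\overline Y$ contains opposite rays, so that $\overline Y$ is ruled with two sections in the boundary. Suppose also that one of the blown-up points lies on such a section. Blowing up this point and contracting the strict transform of the fibre through it gives a new toric model, called an \emph{elementary transformation}. On the open tori it has the form \eqref{eqn:wall}, up to isomorphisms of tori.

\begin{theorem}[Hacking--Keating {\cite[Proposition 3.27]{HK}}]\label{thm:HK}
Any two toric models of a Looijenga pair are connected by a finite sequence of elementary transformations, corner blow-ups and corner blow-downs of toric models.
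\end{theorem}

\section{The log Calabi--Yau surface of a potential}\label{sec:surfaces}

\subsection{The bulk space}
Let $D_w$ be the toric divisor of $w$. Blow up the point $\{1+cx=0\}$ of $D_w$, and continue to blow up the point of the strict transform of $D_w$ lying over it. Denote the $k$th exceptional curve by $E_{w,c,k}$. Near its generic point we have coordinates $u=1+cx$ and $y/u^k$, and the curve is $\{u=0\}$. Therefore
\[
\ord_{E_{w,c,k}}F=\min_j\,(\ord_uF_j+kj).
\]
In particular, $F$ is $(w,c,k)$-mutable if and only if it has no pole along $E_{w,c,k}$.

\begin{lemma}\label{lem:valuations}
Let $E$ be a divisorial valuation of $\C(T)$.
\begin{enumerate}
\item $\ord_E\Omega=-1$ if and only if $E$ is one of the $\nu_w$.
\item $\ord_E\Omega=0$ if and only if $E$ is a curve in $T$ or one of the $E_{w,c,k}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Start from a smooth complete toric surface and blow up the centre of $E$ repeatedly. By Zariski's lemma, $E$ appears as a curve after finitely many steps. By induction, at each stage the polar divisor $D$ of $\Omega$ is a reduced cycle disjoint from the zeros of $\Omega$. The order of $\Omega$ along the next exceptional curve is $-1$ if the centre is a node of $D$, is $0$ if it is a smooth point of $D$, and is positive otherwise.

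In the second case the exceptional curve meets the new cycle at a single smooth point, and in the third case it misses the cycle. Each centre lies on the previous exceptional curve. So the sequence of centres consists of nodes, followed by smooth points of $D$, followed by points outside $D$. Both statements follow by looking at the last centre.
\end{proof}

Let $f$ be convenient with Newton polygon $P$. Let $n_{w,c}$ be the largest $k$ for which $f$ is $(w,c,k)$-mutable. The leading coefficient $f_{-h_w}(x)$ has exactly $\ell_w$ roots in $\C^*$, counted with multiplicity. Hence
\begin{equation}\label{eqn:r}
r_w:=\ell_w-h_w\sum_c n_{w,c}\ \geq\ 0,
\end{equation}
and only finitely many $n_{w,c}$ are nonzero.

\begin{defn}\label{def:bulk}
Let $\cO_f$ be the algebra of Laurent polynomials that are $(w,c,n_{w,c})$-mutable for all $w$ and $c$. The \emph{bulk space} $\Theta_f$ consists of those $\theta\in\cO_f$ that are supported in the interior of $P$ and satisfy $\tau(\theta)=0$.
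\end{defn}

Let $\cE(f)$ be the set of divisorial valuations $E$ with $\ord_E\Omega=0$ and $\ord_Ef\geq0$. By Lemma \ref{lem:valuations}, it consists of the curves in $T$ and the $E_{w,c,k}$ with $1\leq k\leq n_{w,c}$. So $\cO_f$ is the ring of rational functions with no pole along any $E\in\cE(f)$.

\begin{lemma}\label{lem:bulkinv}
Let $\Phi\colon T_1\dashrightarrow T_2$ be volume preserving and let $f_2$ be convenient. If $f_1=\Phi^*f_2$ is a Laurent polynomial, then it is convenient and $\Phi^*\Theta_{f_2}=\Theta_{f_1}$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:valuations}, $\Phi$ matches the toric valuations of the two tori. It also matches $\cE(f_1)$ with $\cE(f_2)$, and therefore $\cO_{f_1}$ with $\cO_{f_2}$. Convenience says that $\nu_w(f)<0$ for all $w$. The support condition says that $\nu_w(\theta)>\nu_w(f)$ for all $w$. Both are preserved, and Lemma \ref{lem:invariance} takes care of the constant term.
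\end{proof}

Choose a smooth complete fan that contains the inner normals of $P$. Let $Y_f$ be obtained from its toric surface by extracting the curves $E_{w,c,k}$ with $1\leq k\leq n_{w,c}$. Let $D=\sum D_w$ be the strict transform of the toric boundary. Then $\Div\Omega=-D$, and the curves of $Y_f$ not contained in $D$ are exactly the elements of $\cE(f)$. In particular $\cO_f=\cO(Y_f\setminus D)$.

\begin{prop}\label{prop:factor}
Let $f_1,f_2$ be convenient, and let $\Phi$ be volume preserving with $\Phi^*f_2=f_1$. Then $\Phi$ is a composition of transformations \eqref{eqn:wall} and isomorphisms of tori, along which the potential remains a Laurent polynomial.
\end{prop}

\begin{proof}
Identify the function fields by $\Phi$, and fix $Y_2=Y_{f_2}$. Its boundary components are toric valuations of $T_1$ by Lemma \ref{lem:valuations}. Choose the fan of $Y_1=Y_{f_1}$ so that it contains all of them. Since $\cE(f_1)=\cE(f_2)$, every curve of $Y_2$ is also a curve of $Y_1$. Thus $\Phi^{-1}$ contracts no curve, and so $\Phi\colon Y_1\to Y_2$ is a morphism \cite[Chapter II]{Be}.

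Factor it into blow-ups of points. Every exceptional curve is a boundary component of $Y_1$, so $\Omega$ has a pole along it. Hence all these blow-ups are corner blow-ups. It follows that $T_1$ and $T_2$ are the open tori of two toric models of $Y_2$ with its boundary. Connect these models by Theorem \ref{thm:HK}. Each intermediate torus lies in the complement of the boundary, where $f_2$ is regular. So $f_2$ restricts to a Laurent polynomial on each of them.
\end{proof}

\subsection{Bulk directions and the canonical map}
The next definition makes sense for $N$ of any rank $n$. For a bulk datum $(f,\Theta)$, let $A\subset\C[N]$ be the subalgebra generated by $f$ and $\Theta$, and let $K$ be its fraction field. If $\C(T)$ is finite over $K$, choose a transcendence basis $u_1,\dots,u_n\in A$ and define $J\in\C[N]\setminus\{0\}$ by
\begin{equation}\label{eqn:J}
du_1\wedge\dots\wedge du_n=J\,\Omega.
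\end{equation}
Another choice of basis multiplies $J$ by an element of $K^*$.

\begin{defn}\label{def:sep}
The datum is \emph{separating} if $\C(T)$ is finite over $K$, $\C(T)=K(J)$, and $J^r\in K$ for some $r\geq1$.
\end{defn}

This holds if $K=\C(T)$. It also holds if $\C(T)/K$ is quadratic and its involution $\sigma$ satisfies $\sigma^*\Omega=-\Omega$, because then $\sigma^*J=-J$.

We return to rank two. For maximally mutable polynomials, the genus in the next statement was computed by Tveiten \cite{Tv}.

\begin{prop}\label{prop:canonical}
Let $f$ be convenient and indecomposable. Then
\begin{equation}\label{eqn:genus}
\dim\Theta_f=\frac12\sum_w r_w(h_w-1).
\end{equation}
If $\Theta_f\neq0$, then $(f,\Theta_f)$ is separating.
\end{prop}

\begin{proof}
We first show that the general fibre of $f$ is irreducible. The algebraic closure of $\C(f)$ in $\C(T)$ is the function field of a curve dominated by a rational surface. So it has the form $\C(u)$, and $f=q(u)$ for a rational function $q$. We may choose $u$ so that $q$ has a pole at infinity. Then $u$ has no poles on $T$ and is a Laurent polynomial. If $q$ had a finite pole $b$, then $u-b$ would be a unit on $T$, hence a monomial. This would force $P$ to lie on a line. Thus $q$ is a polynomial, and it is linear because $f$ is indecomposable. So $\C(f)$ is algebraically closed in $\C(T)$, as required.

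Work on $Y=Y_f$, and let $H=\sum h_wD_w$ be the polar divisor of $f$. For general $\lambda\in\C$, the effective divisor
\[
C_\lambda=\Div(f-\lambda)+H
\]
contains no boundary component and no exceptional curve. It is therefore the closure of $\{f=\lambda\}\subset T$, and it is an integral curve.

On the toric surface, $\sum h_wD_w$ has degree $\ell_w$ on $D_w$. Passing to $Y$ lowers $D_w^2$ by $\sum_cn_{w,c}$ and changes no other intersection number between boundary components. So $H\cdot D_w=r_w$. The arithmetic genus $g$ of $C_\lambda$ satisfies
\[
2g-2=H\cdot(H-D)=\sum_wr_w(h_w-1).
\]
Since $Y$ is rational, $H^0(K_Y)=H^1(K_Y)=0$. The adjunction sequence then gives an isomorphism
\begin{equation}\label{eqn:adjoint}
H^0(Y,\cO(H-D))\longrightarrow H^0(C_\lambda,\omega_{C_\lambda}),\qquad
\theta\longmapsto\theta\,\eta_\lambda,\qquad \eta_\lambda=\Res\frac{\Omega}{f-\lambda}.
\end{equation}
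The left side consists of the $\theta\in\cO_f$ with $\nu_w(\theta)\geq1-h_w$ for every ray $w$ of the fan. This is the space $\C\oplus\Theta_f$. Hence $g=1+\dim\Theta_f$, which proves \eqref{eqn:genus}.

Now let $g\geq2$. By \eqref{eqn:adjoint}, the functions in $\C\oplus\Theta_f$ restrict to the canonical map $\kappa\colon C_\lambda\dashrightarrow\PP^{g-1}$. So $\C(T)$ is finite over $K$, of degree $\deg\kappa$. The image of $\kappa$ is a nondegenerate curve, and therefore has degree at least $g-1$. Pulling back to the normalization of $C_\lambda$, we get
\[
\deg\kappa\cdot\deg\kappa(C_\lambda)\leq\deg\omega_{C_\lambda}=2g-2.
\]
Thus $\deg\kappa\leq2$. If $\deg\kappa=1$, we are done.

If $\deg\kappa=2$, equality holds throughout. Then the canonical system has no base points and its image is a rational normal curve, so $\kappa$ is a finite morphism onto $\PP^1$. The involution $\sigma$ of $\C(T)/K$ fixes $f$ and restricts to the covering involution of $\kappa$. The trace of $\eta_\lambda$ lies in $H^0(\PP^1,\omega_{\PP^1})=0$. Hence $\sigma^*\eta_\lambda=-\eta_\lambda$ for general $\lambda$, which means that $\sigma^*\Omega=-\Omega$.
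\end{proof}

\section{Examples}\label{sec:examples}

The first example shows why the algebra $A$ alone is not enough.

\begin{example}\label{ex:113}
The mirror of $\PP(1,1,3)$ is $f=x+y+x^{-1}y^{-3}$. One edge has height $3$ and length $1$, and the others have height $1$. The bulk space is spanned by $\theta=y^{-1}$, and $A=\C[f,\theta]$ is a polynomial ring. Taking $(u_1,u_2)=(f,\theta)$ gives
\[
J=-\theta\,(x-x^{-1}y^{-3}),\qquad J^2=\Delta:=(f\theta-1)^2-4\theta^5.
\]
So $T\to\Spec A$ has degree two, and the fibres of $f$ are curves of genus two. The ring $A$ says nothing about $\Delta$. The trace does: for $h\in A$ the form $d(Jh\,d\theta)$ is exact, which gives
\[
\tau\Big(\Delta\,\frac{\partial h}{\partial f}+\frac12\,\frac{\partial\Delta}{\partial f}\,h\Big)=0.
\]
We will use identities of this kind to recover the cover in general.
\end{example}

\begin{example}\label{ex:13}
The undeformed period does not determine the mutation class, even for fixed $\dim\Theta_f$. For $a=3$ and $a=4$ put
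\[
f_a=x+x^{-a}y^{13}+x^{a-1}y^{-13}.
\]
The relations among the three exponents $v_1,v_2,v_3$ are generated by $v_1+v_2+v_3=0$. So both polynomials have period $\sum_d\frac{(3d)!}{d!^3}s^{3d}$. All edges have length $1$ and height $13$. Hence $\dim\Theta_{f_a}=18$, and no mutation is possible.

The lattice $N$ is generated by the $v_i$ and $\frac1{13}(av_1+v_2)$. Permuting the vertices changes $a$ modulo $13$ by the group generated by $a\mapsto a^{-1}$ and $a\mapsto1-a$. The orbit of $4$ is $\{4,10\}$. So the two triangles are not isomorphic, and $f_3$ and $f_4$ are not mutation equivalent.
\end{example}

\begin{example}\label{ex:genusone}
The polynomials $x+y+\frac1{xy}$ and $\frac{1+x^3+y^3}{xy}$ have the same period, and both have zero bulk space. They are not mutation equivalent. Indeed, the proof of Proposition \ref{prop:factor} shows that $Y_f\setminus D$ is a mutation invariant. Its Euler characteristic is $\sum n_{w,c}$, which equals $3$ for the first polynomial and $9$ for the second.
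\end{example}

\section{The Torelli theorem}\label{sec:torelli}

\subsection{Reconstruction from the bulk-deformed periods}
In this subsection the lattices have arbitrary rank.

\begin{prop}\label{prop:algebra}
Let $(f,\Theta)$ be a bulk datum with algebra $A$.
\begin{enumerate}
\item If $h\in A$ and $\tau(hA)=0$, then $h=0$.
\item Suppose that $\varphi$ identifies the periods of $(f_1,\Theta_1)$ and $(f_2,\Theta_2)$. Then there is an algebra isomorphism $A_1\to A_2$ which sends $f_1$ to $f_2$, extends $\varphi$, and preserves $\tau$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $h\neq0$. Since $f$ is convenient, the polytope $\Newt(hf^k)=\Newt(h)+k\Newt(f)$ contains the origin for large $k$. By Theorem \ref{thm:DK}, there is an $m\geq1$ with $\tau(h\cdot h^{m-1}f^{km})\neq0$. This proves (1).

For (2), let $S$ be the symmetric algebra of $\C X\oplus\Theta_1$. Define a surjection $\rho_1\colon S\to A_1$ by $X\mapsto f_1$ and $\theta\mapsto\theta$. Define $\rho_2\colon S\to A_2$ by $X\mapsto f_2$ and $\theta\mapsto\varphi(\theta)$. Lemma \ref{lem:moments}(3) says that $\tau\rho_1=\tau\rho_2$. By (1),
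\[
\ker\rho_i=\{G\in S:\ \tau\rho_i(GS)=0\}.
\]
Hence the two kernels are equal.
\end{proof}

\begin{theorem}\label{thm:reconstruction}
Let $(f_1,\Theta_1)$ and $(f_2,\Theta_2)$ be separating bulk data, and let $\varphi\colon\Theta_1\to\Theta_2$ be a linear isomorphism. Then $\varphi$ identifies the periods if and only if there is a volume preserving birational map $\Phi\colon T_1\dashrightarrow T_2$ with
\[
\Phi^*f_2=f_1,\qquad\Phi^*\varphi(\theta)=\theta\quad\text{for all }\theta\in\Theta_1.
\]
\end{theorem}

\begin{proof}
If $\Phi$ exists, then $\varphi$ identifies the periods by Lemma \ref{lem:invariance}.

Conversely, use Proposition \ref{prop:algebra} to identify $A_1$ and $A_2$ with one algebra $A$, which carries one trace $\tau$. Both $\C(T_1)$ and $\C(T_2)$ are finite over its fraction field $K$, so the tori have the same dimension $n$. Fix a transcendence basis $u_1,\dots,u_n\in A$, and define $J_i\in\C[N_i]$ by \eqref{eqn:J}. Choose $r\geq1$ such that both $J_1^r$ and $J_2^r$ lie in $K$.

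The derivations $\partial_b=\partial/\partial u_b$ of $K$ extend uniquely to $\C(T_i)$. Put
\[
\lambda_{i,b}=\frac{\partial_bJ_i}{J_i}=\frac1r\,\frac{\partial_b(J_i^r)}{J_i^r}\ \in K.
\]
We claim that $\lambda_{1,b}=\lambda_{2,b}$.

There is a nonzero $e\in A$ such that, for all $i$ and $b$,
\[
e\,\partial_bA\subset A,\qquad e\,\lambda_{i,b}\in A,\qquad e/J_i\in\C[N_i].
\]
The first two conditions are met by clearing denominators, since $A$ is finitely generated. For the third, write $J_i^r=p_i/q_i$ with $p_i,q_i\in A$. Then $p_i/J_i=q_iJ_i^{r-1}\in\C[N_i]$, so it suffices that $e$ be a multiple of $p_1p_2$.

For any $G\in\C[N_i]$ we have
\[
d\big(G\,du_1\wedge\dots\wedge\widehat{du_b}\wedge\dots\wedge du_n\big)=\pm\,J_i\,(\partial_bG)\,\Omega_i.
\]
The left side is the differential of a regular form on $T_i$. So $J_i\partial_bG$ is a Laurent polynomial with zero constant term. Apply this to $G=e^2h/J_i$ with $h\in A$. We obtain
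\begin{equation}\label{eqn:parts}
\tau\big(\partial_b(e^2h)\big)=\tau\big(e^2\lambda_{i,b}\,h\big),\qquad i=1,2.
\end{equation}
By the choice of $e$, both arguments of $\tau$ lie in $A$, where the two traces agree. The left side of \eqref{eqn:parts} is therefore independent of $i$. Subtracting gives
\[
\tau\big(e^2(\lambda_{1,b}-\lambda_{2,b})\,h\big)=0\qquad\text{for all }h\in A.
\]
The claim now follows from Proposition \ref{prop:algebra}(1).

Consequently every $\partial_b$ annihilates $J_1^r/J_2^r\in K$, so this ratio is a nonzero constant. Embed both $\C(T_i)$ over $K$ in an algebraic closure of $K$. There we have $J_1=cJ_2$ for some $c\in\C^*$. Hence
\[
\C(T_1)=K(J_1)=K(J_2)=\C(T_2).
\]
This equality defines a birational map $\Phi$ which induces the identity on $A$. Equation \eqref{eqn:J} gives $\Phi^*\Omega_2=c\,\Omega_1$, and $c=\pm1$ by Lemma \ref{lem:invariance}.
\end{proof}

\subsection{Laurent polynomials in two variables}

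\begin{theorem}\label{thm:torelli}
Let $f_1,f_2$ be convenient indecomposable Laurent polynomials in two variables, with $\Theta_{f_1}\neq0$. The following are equivalent.
\begin{enumerate}
\item $f_1$ and $f_2$ are mutation equivalent.
\item $f_1=\Phi^*f_2$ for a volume preserving birational map $\Phi$.
\item Some linear isomorphism $\varphi\colon\Theta_{f_1}\to\Theta_{f_2}$ identifies the periods.
\end{enumerate}
Moreover, given $\varphi$ as in \textup{(3)}, a single chain of mutations and isomorphisms of tori takes $f_2+\varphi(\theta)$ to $f_1+\theta$ for every $\theta\in\Theta_{f_1}$.
\end{theorem}

\begin{proof}
Clearly (1) implies (2), and the converse is Proposition \ref{prop:factor}. Assume (2). By Lemma \ref{lem:bulkinv}, $(\Phi^{-1})^*$ restricts to an isomorphism $\Theta_{f_1}\to\Theta_{f_2}$. It identifies the periods by Lemma \ref{lem:invariance}.

Assume (3). Both bulk spaces are nonzero, so both data are separating by Proposition \ref{prop:canonical}. Theorem \ref{thm:reconstruction} gives a map $\Phi$ as in (2) with $\Phi^*\varphi(\theta)=\theta$. Factor it by Proposition \ref{prop:factor}. By Lemma \ref{lem:bulkinv}, every bulk direction remains a Laurent polynomial at each step. This proves the last assertion.
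\end{proof}

\subsection{Relation to other works}

\subsubsection{Bulk deformation by point constraints}
The potentials of \cite{Gr,HLZ} come from point constraints on a smooth surface, and they contain terms of higher order in the $t_j$. Ours are linear in the $t_j$. Linearity is what turns the coefficients of the period into a trace in Lemma \ref{lem:moments}. We make no claim about nonlinear identifications of the parameters.

\subsubsection{Genus one}
Tonkonog \cite{To} asked which Laurent polynomials have the period of $x+y+\frac1{xy}$. The bulk space of this potential is zero, so Theorem \ref{thm:torelli} does not apply to it. In genus one we use only the classification of \cite{KNP}, for which Lutz \cite{Lu} gave a geometric proof.

\section{Periods of Fano polygons}\label{sec:polygons}

We recall the definitions of \cite{ACC}. A \emph{Fano polygon} is a lattice polygon $P$ with primitive vertices and with the origin in its interior. For an edge with inner normal $w$, write
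\[
\ell_w=n_wh_w+\bar r_w,\qquad 0\leq\bar r_w<h_w.
\]
The \emph{singularity content} of $P$ consists of the number $\sum n_w$ and the \emph{basket} of residual singularities, one for each edge with $\bar r_w>0$.

A Laurent polynomial with Newton polygon $P$ is \emph{maximally mutable} if it can follow every chain of mutations of $P$. This means that the corresponding transformations \eqref{eqn:wall}, with $c=1$, take it to Laurent polynomials with the mutated Newton polygons. It has \emph{$T$-binomial edge coefficients} if its coefficients along each edge are those of
\[
(1+x)^{n_wh_w}\ \text{ when }\bar r_w=0,\qquad (1+x)^{n_wh_w}(1+x^{\bar r_w})\ \text{ when }\bar r_w>0.
\]
Let $L^T_P$ be the set of maximally mutable Laurent polynomials with Newton polygon $P$, with $T$-binomial edge coefficients, and with zero constant term. It is a nonempty affine space \cite{ACC,CKPT}.

\begin{lemma}\label{lem:LP}
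Let $P$ be a Fano polygon and let $f\in L^T_P$. Then $f$ is indecomposable and $L^T_P=f+\Theta_f$. Moreover, $\Theta_f=0$ if and only if the basket of $P$ is empty.
\end{lemma}

\begin{proof}
Suppose that $f=q(u)$, where $q$ is a polynomial of degree $d$. Since $\nu_w(f)<0$, we have $\nu_w(f)=d\,\nu_w(u)$ for every $w$. So $P=d\Newt(u)$. The vertices of $P$ are primitive, and hence $d=1$.

The polygon can be mutated $n_w$ times in the direction $w$. So every element of $L^T_P$ is $(w,1,n_w)$-mutable. By \eqref{eqn:r}, we must then have $n_{w,1}=n_w$, $n_{w,c}=0$ for $c\neq1$, and $r_w=\bar r_w$. It follows that every $f'\in L^T_P$ lies in $\cO_f$. As $f'$ and $f$ have the same boundary coefficients and the same constant term, $f'-f\in\Theta_f$.

Conversely, let $\theta\in\Theta_f$, and let $\Phi$ be the composition of a chain of mutations. Then $\Phi^*f$ is a Laurent polynomial. By Lemma \ref{lem:bulkinv}, $\Phi^*\theta$ is a Laurent polynomial supported in the interior of $\Newt(\Phi^*f)$. So $f+\theta$ follows the same chain as $f$, with the same Newton polygons, and $f+\theta\in L^T_P$.

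Finally, $\bar r_w>0$ forces $h_w\geq2$. The last statement now follows from \eqref{eqn:genus}.
\end{proof}

\begin{theorem}\label{thm:polygons}
Let $P_1,P_2$ be Fano polygons. Suppose that there is an affine-linear isomorphism $\varphi\colon L^T_{P_1}\to L^T_{P_2}$ with $\pi_{\varphi(f)}=\pi_f$ for all $f\in L^T_{P_1}$. Then $P_1$ and $P_2$ are mutation equivalent.
\end{theorem}

\begin{proof}
Choose $f_1\in L^T_{P_1}$ and put $f_2=\varphi(f_1)$. By Lemma \ref{lem:LP}, the linear part of $\varphi$ is an isomorphism $\Theta_{f_1}\to\Theta_{f_2}$, and it identifies the periods.

If the basket of $P_1$ is nonempty, then $\Theta_{f_1}\neq0$. Theorem \ref{thm:torelli} shows that $f_1$ and $f_2$ are mutation equivalent. By Section \ref{subsec:mutations}, so are $P_1$ and $P_2$.

If the basket of $P_1$ is empty, then both bulk spaces vanish, and the basket of $P_2$ is empty as well. This case is already known, and we recall the argument. There are ten mutation classes of Fano polygons with empty basket \cite{KNP}. A mutation takes the unique element $f$ of $L^T_P$ to that of the mutated polygon, so $\pi_f$ depends only on the class. On the ten classes, the pair $(\tau(f^2),\tau(f^3))$ takes the values
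\begin{gather*}
(0,6),\quad(4,0),\quad(2,6),\quad(4,6),\quad(6,12),\quad(10,30),\\
(20,96),\quad(54,492),\quad(276,6816),\quad(10260,2021280).
\end{gather*}
These are distinct, which completes the proof.
\end{proof}

\begin{remark}
Conjecture B of \cite{ACC} predicts that the period of $L^T_P$ is, after an affine-linear change of parameters, the regularized quantum period of a generic $\Q$-Gorenstein deformation $X$ of the toric surface of $P$. We do not prove this. Suppose that it holds for $P_1$ and $P_2$, and that the quantum periods of $X_1$ and $X_2$ agree under a linear identification of the twisted sectors. Then $P_1$ and $P_2$ are mutation equivalent by Theorem \ref{thm:polygons}, so $X_1$ and $X_2$ are $\Q$-Gorenstein deformation equivalent \cite{Il,ACC}. Thus the remaining conjecture of \cite{ACC}, that the quantum period determines the surface, holds wherever Conjecture B does.
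\end{remark}

\begin{thebibliography}{99}

\bibitem{ACC} M.~Akhtar, T.~Coates, A.~Corti, L.~Heuberger, A.~Kasprzyk, A.~Oneto, A.~Petracci, T.~Prince and K.~Tveiten, \emph{Mirror symmetry and the classification of orbifold del Pezzo surfaces}, Proc. Amer. Math. Soc. \textbf{144} (2016), 513--527.

\bibitem{ACGK} M.~Akhtar, T.~Coates, S.~Galkin and A.~Kasprzyk, \emph{Minkowski polynomials and mutations}, SIGMA \textbf{8} (2012), 094.

\bibitem{Be} A.~Beauville, \emph{Complex algebraic surfaces}, 2nd ed., Cambridge University Press, 1996.

\bibitem{CCGGK} T.~Coates, A.~Corti, S.~Galkin, V.~Golyshev and A.~Kasprzyk, \emph{Mirror symmetry and Fano manifolds}, European Congress of Mathematics (Krak\'ow, 2012), Eur. Math. Soc., 2013, 285--300.

\bibitem{CKPT} T.~Coates, A.~Kasprzyk, G.~Pitton and K.~Tveiten, \emph{Maximally mutable Laurent polynomials}, Proc. R. Soc. A \textbf{477} (2021), 20210584.

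\bibitem{DK} J.~J.~Duistermaat and W.~van der Kallen, \emph{Constant terms in powers of a Laurent polynomial}, Indag. Math. \textbf{9} (1998), 221--231.

\bibitem{Gr} M.~Gross, \emph{Mirror symmetry for $\PP^2$ and tropical geometry}, Adv. Math. \textbf{224} (2010), 169--245.

\bibitem{GHK} M.~Gross, P.~Hacking and S.~Keel, \emph{Mirror symmetry for log Calabi--Yau surfaces I}, arXiv:1106.4977v1.

\bibitem{HK} P.~Hacking and A.~Keating, \emph{Homological mirror symmetry for log Calabi--Yau surfaces}, with an appendix by W.~Lutz, Geom. Topol. \textbf{26} (2022), 3747--3833.

\bibitem{HLZ} H.~Hong, Y.-S.~Lin and J.~Zhao, \emph{Bulk-deformed potentials for toric Fano surfaces, wall-crossing and period}, arXiv:1812.08845.

\bibitem{Il} N.~O.~Ilten, \emph{Mutations of Laurent polynomials and flat families with toric fibers}, SIGMA \textbf{8} (2012), 047.

\bibitem{KNP} A.~Kasprzyk, B.~Nill and T.~Prince, \emph{Minimality and mutation-equivalence of polygons}, Forum Math. Sigma \textbf{5} (2017), e18.

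\bibitem{KY} S.~Keel and T.~Y.~Yu, \emph{The Frobenius structure theorem for affine log Calabi--Yau varieties containing a torus}, Ann. of Math. \textbf{198} (2023), 419--536.

\bibitem{Lu} W.~Lutz, \emph{Mirrors to del Pezzo surfaces and the classification of $T$-polygons}, arXiv:2112.08246.

\bibitem{Ma} T.~Mandel, \emph{Theta bases and log Gromov--Witten invariants of cluster varieties}, Trans. Amer. Math. Soc. \textbf{374} (2021), 5433--5471.

\bibitem{OP} A.~Oneto and A.~Petracci, \emph{On the quantum periods of del Pezzo surfaces with $\frac13(1,1)$ singularities}, arXiv:1507.08589.

\bibitem{To} D.~Tonkonog, \emph{String topology with gravitational descendants, and periods of Landau--Ginzburg potentials}, arXiv:1801.06921.

\bibitem{Tv} K.~Tveiten, \emph{Period integrals and mutation}, arXiv:1501.05095.

\end{thebibliography}

\end{document}
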